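\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm,mathrsfs}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\scrB}{\mathscr{B}}
\newcommand{\scrC}{\mathscr{C}}
\newcommand{\scrE}{\mathscr{E}}
\newcommand{\scrW}{\mathscr{W}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\vphi}{\varphi}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ord}{ord}

\newtheorem{thm}{Theorem}[section]
\newtheorem{ppn}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
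\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Eigenvariety Components of Finite Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Coleman and Mazur asked whether a nonordinary irreducible component of
the eigencurve can have finite degree over weight space. We show that
this never happens on a Hilbert modular eigenvariety, or on the
eigenvariety of a definite unitary group of any rank that is split at
$p$. There is no condition on the prime $p$, on its ramification in
the totally real field, or on the residual representation. The main
result is local: a family of trianguline representations that has
finite degree over a whole component of weight space is ordinary. The
same holds over a single line of parallel weights.
\end{abstract}

\tableofcontents

\section{Introduction}

Hida's ordinary families are finite over weight space. When Coleman
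and Mazur constructed the eigencurve in \cite{CM}, they asked whether
any component of positive slope has finite degree over weight space.
The question makes sense for every eigenvariety. The expected answer
is no, so that finite degree should characterize Hida families.

For the eigencurve the answer was found in two steps. Hattori--Newton
\cite{HN} proved, as Chenevier had predicted, that a component of
finite degree is finite over weight space. They used the properness
theorem of Diao--Liu \cite{DL}. An argument of Chenevier then shows
that the component is ordinary, provided one knows the halo conjecture
on slopes near the boundary of weight space. That conjecture is due to
Liu--Wan--Xiao \cite{LWX} for definite quaternion algebras over
$\bbQ$; see Diao--Yao \cite{DY} for $\GL_2$.

Both inputs are incomplete in higher dimension. For Hilbert modular
forms, Ren--Zhao \cite{RZ} prove a halo theorem when $p$ splits
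completely. Hattori \cite{Ha} proves properness at certain integral
weights. Zhu \cite{Z} proves it under a hypothesis on Sen polynomials,
and unconditionally when there is one prime above $p$. To our
knowledge the question has remained open for general totally real
fields, and for unitary groups in three or more variables.

In this paper we answer it for these eigenvarieties, and for any other
that carries Galois representations with the usual properties:
\emph{an irreducible component has finite degree over weight space if
and only if it is ordinary} (Theorem \ref{thm-global}). We also prove
the finer statement in which weight space is replaced by any translate
of a line of parallel weights. Thus a nonordinary family cannot
acquire a branch of finite degree by being restricted to such a line.

The proof uses no halo theorem and no estimate on Newton polygons of
$U_p$. We attach to the family a norm $b$ of a Frobenius eigenvalue,
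which lies in the Iwasawa algebra, and we show that $b$ is a unit.
First, $b$ has no zeros. Here, like Diao--Liu, we compare a
crystalline period with the de~Rham period it induces. We need a
quantitative form of the comparison, in order to allow Sen weights
that are very well approximated by integers. Second, $b$ is nonzero
modulo $p$. This rests on a spectral gap for the action of $\Ga_K$ in
characteristic $p$, which pins down the first step of the
triangulation near the boundary of weight space. A winding number is
then constant there, and it bounds the slope. As in \cite{P}, the
graded pieces are examined only as $\Ga_K$-modules, with no regard to
their $\vphi$-slopes. The gap is a variant of the estimates of Tate
and Cherbonnier--Colmez \cite{CC}, and our use of it resembles Robba's
decomposition of differential modules by radii of convergence (see
\cite{Ke}).

The paper is arranged as follows. In \S\ref{sect-review} we collect
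what we need about $(\vphi,\Ga_K)$-modules in families. In
\S\ref{sect-local} we state and prove the local theorem, and show by
examples why its hypotheses are there. In \S\ref{sect-global} we apply
it to eigenvarieties.

\section{Review of $(\vphi,\Ga_K)$-modules in families}
\label{sect-review}

Let $K/\bbQ_p$ be finite, with uniformizer $\varpi_K$. Our coefficient
field $E/\bbQ_p$ is finite, and we enlarge it whenever convenient. Its
ring of integers, uniformizer and residue field are $\calO$, $\varpi$
and $k$. We normalize $v(p)=1$. Points of rigid spaces are always
classical points. The general reference for this section is
\cite[\S\S2.2, 6.2]{KPX}.

\subsection{Annuli and their operators}\label{sect-annuli}

For an interval $J\subset(0,\infty)$, let $\bbA_J$ be the annulus
$v(X)\in J$. If $g\neq0$ is a function on $\bbA_J$ over a complete
field, write $v(g,s)$ for its Gauss valuation at $s\in J$. This is a
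concave, piecewise affine function of $s$ with integer slopes. The
slope drops at $s$ by the number of zeros of $g$ on the circle
$v(X)=s$.

Let $q=p^f$ be the order of the residue field of $K(\mu_{p^\infty})$.
The Robba ring $\calR$ of $K$ with coefficients in $E$ is a product of
$f$ copies of the Robba ring in one variable $X$, permuted
transitively by $\vphi$. We fix one factor, and do all our analysis
on it. It is preserved by $\Phi=\vphi^f$ and by an open subgroup
$\Ga\cong\bbZ_p$ of $\Ga_K$. Let $\calO^\dag$ be its subring of series
with coefficients in $\calO$, so that $\calO^\dag/\varpi=k(\!(X)\!)$.
We use the following standard facts, the last two for $J$ close to
$0$.
\begin{itemize}
\item There is $\pi\in\calO^\dag$ with $\ga(1+\pi)=(1+\pi)^{\chi(\ga)}$,
where $\chi$ is the cyclotomic character. Modulo $\varpi$, one has
$\pi\in Xk[\![X]\!]$, and $k(\!(X)\!)/k(\!(\pi)\!)$ is finite separable.
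For $\ga\in\Ga$, the element $\ga(X)/X\in\calO^\dag$ reduces into
$1+Xk[\![X]\!]$.
\item $\Phi$ induces a finite free map $\bbA_{J/q}\to\bbA_J$, and
$v(\Phi g,s/q)=v(g,s)$. It has a continuous left inverse $\Psi$ with
$\Psi(\Phi(g)g')=g\Psi(g')$.
\item $t=\log(1+\pi)$ has simple zeros, with $v(X)$ arbitrarily small.
The Lie algebra of $\Ga$ acts by a derivation $\nabla$ with
$\nabla t=t$.
\end{itemize}

\subsection{Modules over affinoids}\label{sect-affinoids}

Let $V$ be a finite free representation of $G_K$ over a reduced
affinoid algebra $S$. By \cite{BC}, \cite[Theorem 2.2.17]{KPX} it has
a $(\vphi,\Ga_K)$-module $D=D(V)$, compatible with base change. On our
factor this is a vector bundle on the relative annulus
$\bbA_{(0,s_0]}$, for some $s_0>0$. We write $D_J$ for its sections
over a compact $J$. One has $\Phi^*D_J\cong D_{J/q}$, and operators
$\nabla$ on $D_J$ and $\Psi\colon D_{J/q}\to D_J$. At a zero of $t$,
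the operator $\nabla$ on the fiber of $D$ is the $\sigma$-part of the
Sen operator, for some $\sigma\colon K\to E$.

Embed $D_J$ as a direct summand of a free module, and let $v(e,s)$ be
the least Gauss valuation of a coordinate of $e$. This is concave in
$s$. It changes by $O(1)$ if the embedding is changed, and
\begin{equation}\label{eqn-frob}
v(\Phi e,s/q)=v(e,s)+O(1)\qquad\text{when }s,\ s/q\in J.
\end{equation}
The constants depend only on finitely many matrices. They are
therefore uniform over all base changes from $S$ to valued fields.

A morphism between two modules defined on $\bbA_{(0,s_0]}$ is itself
defined there, as one sees by applying $\Psi$. It has the same rank at
a point and at the image of that point under $\Phi$.

A continuous character $\delta$ of $K^\times$ has a rank one module
$\calR(\delta)$, whose Sen weights are called the weights of $\delta$.
They depend only on $\delta|_{\calO_K^\times}$. Let $\mu_a$ be the
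unramified character with $\mu_a(\varpi_K)=a$. Then $\calR(\mu_a)$ has
a basis fixed by $\Ga$, on which $\Phi$ acts by a fixed positive power
of $a$. We always denote this power by $\alpha$. In particular, the
$\Ga$-module $\calR(\delta)$ depends only on
$\delta|_{\calO_K^\times}$. A module over a field is \emph{trianguline}
with parameter $(\delta_1,\dots,\delta_d)$ if it has an increasing
filtration with successive quotients
$\calR(\delta_1),\dots,\calR(\delta_d)$. By the preceding paragraph,
this is a filtration by subbundles on any $\bbA_{(0,s_0]}$ where the
module and all the $\calR(\delta_j)$ are defined.

\begin{lem}\label{lem-section}
Let $S$ be the ring of a closed annulus, possibly a circle, and let
$a\in S^\times$. If there is a nonzero morphism
$\calR(\mu_{a(x)})\to D(V_x)$ for infinitely many $x$, then there is a
nonzero morphism $\calR(\mu_a)\to D(V)$.
\end{lem}

\begin{proof}
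By \cite[Theorems 4.4.3 and 4.4.5]{KPX}, the cohomology of
$D(V)\otimes\calR(\mu_a^{-1})$ is computed by a perfect complex in
degrees $[0,2]$, compatibly with base change. If its $H^0$ vanished,
then the $H^0$ of a fiber could be nonzero only on the finite support
of the torsion of its $H^1$.
\end{proof}

\subsection{Modules near the boundary of the disk}\label{sect-boundary}

Now let $V$ be a finite free representation of $G_K$ over
$\calO[\![T]\!]$. For a point $x\neq0$ of the open unit disk, put
$u=v(T(x))$ and use the rescaled valuations
\[
w=v/u,\qquad w(g,\theta)=v(g,u\theta)/u.
\]
We say that $x$ is \emph{near the boundary} if $u$ is small, that is,
if $w(\varpi)$ is large. For an integer $N$ and a compact interval
$I\subset(0,\infty)$ with rational endpoints, let $\scrB_{N,I}$ be the
ring of series $\sum_{i,j\in\bbZ}b_{ij}T^iX^j$, with $b_{ij}\in\calO$,
such that
\[
N\ord_\varpi(b_{ij})+i+j\theta\to\infty\qquad\text{for all }\theta\in I.
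\]
If $w(\varpi)\geq N$, such a series specializes at $x$ to an element
of the ring $\calO_x(I)$ of functions on $\bbA_{uI}$.

\begin{thm}[Bellovin \cite{Be}]\label{thm-bellovin}
For $N$ large there is $\theta_1>0$, and there are finite projective
$\scrB_{N,I}$-modules $D_I$ for $I\subset(0,\theta_1]$, compatible
with restriction, with a continuous semilinear action of $\Ga$ and
isomorphisms $\Phi^*D_I\cong D_{I/q}$. Their specialization at $x$ is
a model of $D(V_x)$ on $\bbA_{(0,u\theta_1]}$.
\end{thm}

This is the overconvergence theorem of \cite{Be} for the
pseudoaffinoid algebra $\calO[\![T]\!]\langle\varpi/T^N\rangle[1/T]$.
It implies that Equation \ref{eqn-frob} holds with $w$ in place of
$v$, uniformly for $x$ near the boundary.

\subsection{Pseudocharacters}

\begin{lem}\label{lem-pseudo}
Let $R$ be a complete Noetherian local domain of characteristic $0$
with finite residue field. Let $\calT$ be a continuous $R$-valued
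pseudocharacter of a profinite group $G$.
\begin{enumerate}
\item Over some domain $R'$ finite over $R$, $\calT$ is the trace of a
finite torsion-free module with continuous $G$-action. Its fibers are
semisimple outside a proper closed subset.
\item If $R=\calO[\![T]\!]$, then some multiple $r\calT$, $r\geq1$, is
the trace of a finite free $R$-module with the same properties.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite{T}, $\calT$ is the trace of a semisimple representation over
$\Frac R'$, for some $R'$. The trace form is nondegenerate on the span
of the image of $G$. So the coordinates of $g\in G$ in this span are
fixed linear combinations of finitely many values $\calT(gg_i)$.
Hence the image of $R'[G]$ is finite over $R'$, and $G$ maps to it
continuously. This gives a stable lattice. Outside a proper closed
subset the trace form stays nondegenerate, and there the fibers are
semisimple. For (2), view the lattice as an $R$-module and take its
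reflexive hull. This is free, since $R$ is regular of dimension $2$.
\end{proof}

\section{Local theory}\label{sect-local}

\subsection{Trianguline families of finite degree}\label{sect-defs}

Let $\Lambda$ be a power series ring over $\calO$ in finitely many
variables, and let $W$ be the corresponding open polydisk. Fix
continuous characters
$\kappa_1,\dots,\kappa_d\colon\calO_K^\times\to\Lambda^\times$. A
point of $W$ is \emph{generic} if no weight of any $\kappa_i/\kappa_j$,
$i\neq j$, is an integer there. A \emph{line} in $W$ is a map from the
open unit disk induced by a local homomorphism
$\Lambda\to\calO[\![T]\!]$. Let $\omega$ be the character
\[
\omega(z)=(1+T)^{\log N_{K/\bbQ_p}(z)}\qquad(z\in\calO_K^\times).
\]
A line is \emph{regular} if each $\kappa_j$ pulls back to a constant
character times $\omega^{c_j}$, where $c_1,\dots,c_d$ is a strictly
monotone sequence of integers.

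Let $G_K\to G$ be a continuous map to a profinite group. A
\emph{trianguline family} over $W$ consists of a reduced rigid space
$\scrC\to W$, a continuous $d$-dimensional pseudocharacter
$\calT\colon G\to\calO(\scrC)$, and continuous characters
$\delta_j\colon K^\times\to\calO(\scrC)^\times$ extending the
$\kappa_j$, such that:
\begin{itemize}
\item[(T1)] the functions $a_i=(\delta_1\cdots\delta_i)(\varpi_K)$
satisfy $|a_i|\leq1$;
\item[(T2)] for $x\in\scrC$ above a generic point of $W$, the
semisimple representation $\rho_x$ of $G$ with trace $\calT_x$ is
trianguline on $G_K$, with parameter
$(\delta_{1,x},\dots,\delta_{d,x})$.
\end{itemize}
The family is \emph{ordinary} if $|a_i|=1$ everywhere, for all $i$. In
that case the triangulations in (T2) are \'etale, so they come from
full flags of $G_K$-subrepresentations. The family has \emph{finite
degree} if $\scrC$ is irreducible and $\scrC\to W$ is finite and
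surjective over $\{h\neq0\}$, for some nonzero $h\in\Lambda$.

\begin{thm}\label{thm-local}
Suppose that every point of $W$ lies on a regular line. Then every
trianguline family of finite degree over $W$ is ordinary.
\end{thm}

We deduce this in \S\ref{sect-proof} from the next two propositions,
whose proofs occupy the intervening sections.

\begin{ppn}\label{ppn-zero}
Let $V$ be a finite free representation of $G_K$ over
$E\langle T\rangle$, and let $0\neq a\in E\langle T\rangle$. Assume
the following.
\begin{enumerate}
\item For each $\sigma$, the $\sigma$-part of the Sen polynomial is
$YQ_\sigma(Y)$, where $Q_\sigma(\la)\neq0$ in $E\langle T\rangle$ for
every $\la\in\bbZ_p$.
\item For all but countably many $x$, there is a nonzero morphism
$\calR(\mu_{a(x)})\to D(V_x)$.
\end{enumerate}
Then $a(0)\neq0$.
\end{ppn}

\begin{ppn}\label{ppn-boundary}
Let $V$ be a free representation of $G_K$ of rank $d$ over
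$\calO[\![T]\!]$, and let $0\neq a\in\calO[\![T]\!]$. For
$2\leq j\leq d$, let $\epsilon_j\colon\calO_K^\times\to\calO^\times$
be a continuous character and $n_j$ a nonzero integer. Assume that,
for all but countably many $x$, the module $D(V_x)$ is trianguline
with a parameter satisfying
\[
\delta_1=\mu_{a(x)},\qquad
\delta_j|_{\calO_K^\times}=\epsilon_j\,\omega_x^{n_j}\quad(j\geq2).
\]
Then $\varpi$ does not divide $a$.
\end{ppn}

\subsection{Zeros of the Frobenius eigenvalue}

We will work on the circle $v(T)=u$, where $u$ is a large integer. Put
$\xi=T/p^u$. Let $\calF$ be the field of series
$\sum_{n\in\bbZ}b_n\xi^n$, with $b_n\in E$ bounded and $b_n\to0$ as
$n\to-\infty$, valued by $\min v(b_n)$. It is complete, and it
contains the functions on the circle. Write
$\calF=\calF^+\oplus\calF^-$, according as $n\geq0$ or $n<0$. The two
projections do not decrease valuations. For $0\neq g\in\calF^+$, let
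$\ind g$ be the least $n$ with $v(b_n)=v(g)$. This is additive in
products.

\begin{lem}\label{lem-divisors}
Let $Q\in E\langle T\rangle[Y]$ be monic, with $Q(\la)\neq0$ for all
$\la\in\bbZ_p$. Put $g_l=\prod_{j=1}^l jQ(j)$. There are constants
$n_0$ and $C$ such that, whenever $u\geq C(1+\log l)$,
\[
\ind g_l\leq n_0\qquad\text{and}\qquad v(g_l)\leq C(u+l).
\]
\end{lem}

\begin{proof}
Write $Q(\la)=\sum_n b_n(\la)T^n$. By compactness of $\bbZ_p$, there
are $c$ and $n_1$ such that $v(b_n(\la))\geq-c$ always, and such that
each $\la$ has some $n\leq n_1$ with $v(b_n(\la))\leq c$. For $u>2c$
this gives
\[
\ind Q(\la)\leq n_1\qquad\text{and}\qquad v(Q(\la))\leq c+n_1u.
\]
Let $\la_1,\dots,\la_r$ be the roots of $Q$ at $T=0$, and choose
$j_i\in\{1,\dots,l\}$ maximizing $v(j_i-\la_i)$. We use the bounds
just obtained for $j_1,\dots,j_r$. For any other $j\leq l$ we have
$v(j-\la_i)\leq v(j-j_i)$, and so
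\[
v(b_0(j))\leq\sum_i v(j-j_i)\leq r\log l/\log p.
\]
For $u$ as in the statement, the constant term of $Q(j)$ therefore
dominates: $\ind Q(j)=0$ and $v(Q(j))=v(b_0(j))$. It remains to note
that $\sum_{j\neq j_i}v(j-j_i)\leq2l$ and $v(l!)\leq l$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ppn-zero}]
Suppose that $\alpha$ vanishes at $T=0$ to order $m\geq1$.

\emph{Step 1: choices.} Choose a zero $y$ of $t$ with
$s_y=v(X(y))<s_0/q$, and enlarge $E$ so that $y$ is rational. A small
closed disk about $y$ has the form $v(z)\geq0$, where $z$ is a
constant multiple of $t$. Let $S_0$ be the ring of a small closed disk
about $T=0$. If both disks are small enough, $D=D(V)$ is free on their
product. Let $d$ be its rank. In a basis we have
\[
\nabla=z\frac{\partial}{\partial z}+\sum_{j\geq0}\Theta_jz^j,
\]
with $\Theta_j\in M_d(S_0)$ bounded. By (1),
$\det(\Theta_0+Y)=YQ(Y)$ with $Q$ as in Lemma \ref{lem-divisors}. In
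particular $Q(0)\neq0$, so $\ker\Theta_0$ has rank one. Choose
$\varepsilon\in S_0^d$ in this kernel with $\varepsilon(0)\neq0$.

Take $n_0$ from the lemma, and choose $N$ with $mN>n_0$. Put
$J=[s_y/q^{N+2},\,qs_y]$, and embed $D_J$ as a summand of a free
module. All implied constants below depend only on these choices.

By Lemma \ref{lem-section}, applied on the circle $v(T)=u$, there is a
nonzero section $e$ of $D$ with coefficients in $\calF$ such that
\[
\Phi e=\alpha e\qquad\text{and}\qquad\nabla e=0.
\]
Put $v(e)=\min_{s\in J}v(e,s)$, and expand $e=\sum e_jz^j$ near $y$,
with $e_j\in\calF^d$.

\emph{Step 2: $e_0$ is not too small.} We claim that
\begin{equation}\label{eqn-lower}
v(e_0)\leq v(e)+C_1u
\end{equation}
for a constant $C_1$. Write $J=[s',s'']$. Equation \ref{eqn-frob}
gives $v(e,qs)-v(e,s)=mu+O(1)$. By concavity, the slopes of
$v(e,\cdot)$ on $[qs',s''/q]$ lie between the slopes of its chords
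over $[s',qs']$ and $[s''/q,s'']$. They are therefore $O(u)$. Using
the functional equation once more, we get $v(e,s)=v(e)+O(u)$ on all of
$J$.

Let $g$ be a coordinate of $e$ with $v(g,s_y)=v(e,s_y)$. At the ends
of $J$ we have $v(g,\cdot)\geq v(g,s_y)-O(u)$. By concavity, $g$ has
$O(u)$ zeros on the circle $v(X)=s_y$. On that circle $g$ is thus a
unit times a polynomial of degree $O(u)$. Hence its valuation on the
disk $v(z)\geq1$ is at most $v(e)+O(u)$, that is,
\[
\min_j\,(v(e_j)+j)\leq v(e)+O(u).
\]
Since $v(e_j)\geq v(e)-O(1)$ for all $j$, there is an index $j=O(u)$
with $v(e_j)\leq v(e)+O(u)$.

The equation $\nabla e=0$ says that
$(\Theta_0+j)e_j=-\sum_{i<j}\Theta_{j-i}e_i$. By induction and
Cramer's rule,
\begin{equation}\label{eqn-recursion}
g_je_j=M_je_0,\qquad\text{where }M_j\in M_d(S_0),\quad v(M_j)\geq-O(j).
\end{equation}
For our index $j=O(u)$, Lemma \ref{lem-divisors} gives
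$v(g_j)\leq O(u)$. This proves Equation \ref{eqn-lower}.

\emph{Step 3: $e$ is nearly holomorphic in $\xi$.} Let $l=C_2u$, where
the integer $C_2$ will be chosen at the end. The vector $e_0$ is
nonzero and is killed by $\Theta_0$. So we may multiply $e$ by an
element of $\calF^\times$ to arrange that
\[
e_0=g_l\,\varepsilon.
\]
This does not affect Equation \ref{eqn-lower}. By Equation
\ref{eqn-recursion}, the vectors $e_0,\dots,e_l$ now have entries in
$S_0\subset\calF^+$.

Decompose the coordinates of $e$ on $\bbA_J$ as $e=e^++e^-$, using
$\calF=\calF^+\oplus\calF^-$. This commutes with Taylor expansion at
the $E$-point $y$. Hence every coordinate of $e^-$ vanishes at $y$ to
order at least $l$. Its valuation function is at least $v(e)$ at the
ends of $J$, and its slope drops by at least $l$ at $s_y$. By
concavity there is $c>0$, depending only on $J$ and $s_y$, with
\[
v(e^-,s_y/q^N)\geq v(e)+cl.
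\]

\emph{Step 4: Frobenius.} On the circle $v(X)=s_y$ we have
$e=\alpha^N\Psi^N(e)$, where $\Psi^N$ is applied to the restriction of
$e$ to the circle $v(X)=s_y/q^N$. Consider the projector from our free
module onto $D$, the operator $\Psi^N$, and evaluation at $y$. All
three are defined over $S_0$. They are therefore bounded independently
of $u$, and they preserve the property of having coefficients in
$\calF^+$. Since $\alpha^N\in\xi^{mN}\calF^+$, we obtain
\[
e_0\in\xi^{mN}(\calF^+)^d+e',\qquad\text{with }v(e')\geq v(e)+cl-O(1).
\]
On the other hand, for $u$ large, $\varepsilon$ is dominated by its
constant term, and $\ind g_l\leq n_0$. So for some $n\leq n_0<mN$, the
coefficient of $\xi^n$ in $e_0$ has valuation $v(e_0)$. It follows
that
\[
v(e_0)\geq v(e)+cC_2u-O(1).
\]
If $cC_2>C_1$ and $u$ is large, this contradicts Equation
\ref{eqn-lower}.
\end{proof}

\subsection{A spectral gap in characteristic $p$}\label{sect-gap}

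We use the notation of \S\ref{sect-boundary}. Fix an \emph{irrational}
$\theta_0>0$ and an element $1\neq\ga\in\Ga$. Let $\scrB$ be the union
of the rings $\scrB_{N,I}$, as $N$ grows and $I$ shrinks to
$\theta_0$. It contains $\calO^\dag$ and $\calO[\![T]\!]$, and $\ga$
acts on it, fixing $T$.

Let $H_0$ be the ring of series $\sum b_{ij}T^iX^j$ over $k$ whose
nonzero terms satisfy $i+j\theta_0\to\infty$. Value it by
$w_0=\min(i+j\theta_0)$. Distinct monomials have distinct valuations,
so $H_0$ is a complete field. Likewise, the Laurent series over the
residue field of $x$ that converge for $w(\cdot,\theta_0)$ form a
complete field $H_x$.

Reduction modulo $\varpi$ maps $\scrB$ to $H_0$, and we write $w_0(g)$
for the valuation of the image of $g$. If this image is nonzero, a
single monomial dominates $g$ for large $N$ and small $I$. This has
two consequences. First, $g$ is then a unit, so that $\scrB$ is a
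local ring. Second, for every $g\in\scrB$,
\begin{equation}\label{eqn-limit}
w(g(x),\theta)\longrightarrow w_0(g)\qquad
\text{as }u\to0\text{ and }\theta\to\theta_0.
\end{equation}
If $w_0(g)$ is finite, then $w(g(x),\theta_0)=w_0(g)$ for all $x$ near
the boundary.

We say that an operator $L$ on a valued module has \emph{loss at most
$c$} if $w(Lg)\leq w(g)+c$ for all $g$.

\begin{lem}\label{lem-gap}
For $0\neq b\in\bbZ_p$, the operator $(1+T)^b\ga-1$ has finite loss on
$H_0$.
\end{lem}

\begin{proof}
Put $\psi=(1+T)^b$. Then $\beta=w_0(\psi-1)$ is a positive integer.
Choose a power $P$ of $p$ with $P\theta_0>\beta$. The operator
$\psi\ga-1$ does not decrease valuations, so it suffices to treat its
$P$th power, which is $\psi^P\ga^P-1$.

Let $H'\subset H_0$ be the subfield of series in $T$ and $X^P$. On
$H'$ the operator $\ga-1$ raises valuations by at least $P\theta_0$.
So $\ga^P-1=(\ga-1)^P$ raises them by at least $P^2\theta_0>P\beta$.

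Since $k(\!(X)\!)/k(\!(\pi)\!)$ is separable, the elements
$(1+\pi)^i$, $0\leq i<P$, form a basis of $H_0$ over $H'$. The
valuation of an element differs by $O(1)$ from the least valuation of
its coordinates. Our operator is diagonal in this basis. It acts on
the $i$th coordinate by
\[
g\longmapsto\psi^P\la_i\ga^P(g)-g,\qquad
\la_i=(1+\pi)^{i(\chi(\ga)^P-1)}\in H'.
\]
Now $w_0(\psi^P-1)=P\beta$ is an integer, while $w_0(\la_i-1)$ is
infinite or a positive multiple of $\theta_0$. The two differ, so
$w_0(\psi^P\la_i-1)\leq P\beta$. The displayed map therefore has loss
at most $P\beta$.
\end{proof}

\begin{lem}\label{lem-transfer}
Let $A\in M_r(\scrB)$ have $w_0(A)\geq0$, put $L=A\ga-1$, and let
$c\geq0$.
\begin{enumerate}
\item If $L$ has loss at most $c$ on $H_x^r$ for points $x$
arbitrarily near the boundary, then it has loss at most $c$ on
$H_0^r$.
\item Suppose that $L$ has loss at most $c$ on $H_0^r$. Then, for $I$
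small and all $x$ near the boundary, $L$ is bijective on
$\calO_x(I)^r$, with loss at most $c+1$ for each $w(\cdot,\theta)$,
$\theta\in I$. In particular it has loss at most $c+1$ on $H_x^r$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Apply Equation \ref{eqn-limit} to $g$ and $Lg$, where $g$ is a
vector of Laurent polynomials in $T$ and $X$. The reductions of such
$g$ are dense in $H_0^r$.

(2) Choose a power $P$ of $p$ with $P\theta_0>c+3$. Write
$g=\sum_{i=0}^{P-1}X^ig_i$, with $g_i$ a vector of series in $X^P$.
This decomposition is orthogonal for every Gauss valuation. Define
\[
L'g=\sum_i(A\ga(X)^i-X^i)g_i.
\]
Then $L'$ is linear over the ring of series in $X^P$, and it is given
by a square matrix of size $rP$ with entries in $\scrB$. The
difference $(L-L')g=\sum_iA\ga(X)^i(\ga g_i-g_i)$ has valuation at
least
\[
w(g)+w(A)+w\big((\ga(X)/X)^P-1\big).
\]
So $L-L'$ raises valuations by more than $c+2$. This holds on $H_0^r$
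and, by Equation \ref{eqn-limit}, for all $(u,\theta)$ close to
$(0,\theta_0)$.

It follows that $L'$ has loss at most $c$ on $H_0^r$. Its determinant
is thus nonzero in $H_0$, so its matrix is invertible over $\scrB$.
Apply Equation \ref{eqn-limit} to the entries of the inverse. We find
that $L'$ is bijective on $\calO_x(I)^r$ with loss at most $c+1$, for
$I$ small and $x$ near the boundary. A geometric series gives the same
for $L$.
\end{proof}

\subsection{Slopes near the boundary}

\begin{proof}[Proof of Proposition \ref{ppn-boundary}]
We call $x$ \emph{good} if it is near the boundary and outside the
countable exceptional set. For good $x$, let $e_x$ be the image in
$D(V_x)$ of the basis of $\calR(\mu_{a(x)})$. It is fixed by $\Ga$, it
satisfies $\Phi e_x=\alpha(x)e_x$, and it vanishes nowhere.

Extend each $\epsilon_j$ to a character $G_K\to\calO^\times$.
Replacing $K$ by a finite extension preserves the hypotheses, with $a$
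replaced by a power. So we may assume that these characters are
trivial modulo $\varpi$.

Take $\theta_1$ from Theorem \ref{thm-bellovin}, and fix an irrational
$\theta_0<\theta_1/q$. Since $\scrB$ is local, $D$ is free over it.
In a basis, $\ga$ acts by $g\mapsto A\ga(g)$ with
$A\in\GL_d(\scrB)$. Choose $\ga\neq1$ so close to $1$ that
$w_0(A-1)>0$. Put $\Delta=A\ga-1$. For $x$ near the boundary, $\Delta$
does not decrease valuations on $H_x^d$.

\emph{Step 1: there is $c\geq0$ such that $\Delta$ has loss at most
$c$ on $H_x^d/H_xe_x$, for all good $x$.} By \cite{CC}, the module of
the Galois character $\epsilon_j$ descends to $\calO^\dag$, and its
reduction modulo $\varpi$ is trivial. So for $j\geq2$ the $\Ga$-module
$\calR(\delta_j)$ has a basis on which $\ga$ acts by
\[
h_j\,(1+T(x))^{b_j},\qquad h_j\in1+\varpi\calO^\dag,\quad
0\neq b_j\in\bbZ_p,
\]
with $h_j$ and $b_j$ independent of $x$. By Lemmas \ref{lem-gap} and
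\ref{lem-transfer}(2), $\Delta$ has loss at most some $c_1$ on each of
these lines over $H_x$. The loss on a line does not depend on how the
line is normed.

The losses add in extensions. Indeed, let $M'\subset M$ be stable
subquotients of $H_x^d$, with the induced valuations, and suppose that
the losses on $M'$ and $M/M'$ are at most $c'$ and $c''$. Given
$g\in M$, there is $g'\in M'$ with $w(g-g')\geq w(\Delta g)-c''$. Then
$w(\Delta g')\geq w(\Delta g)-c''$, whence
$w(g)\geq w(\Delta g)-c'-c''$. So we may take $c=(d-1)c_1$.

\emph{Step 2: an approximate fixed vector, independent of $x$.} Put
$\eta=2c+5$. Since $\Delta e_x=0$, Lemma \ref{lem-transfer}(2) shows
that $\Delta$ does not have finite loss on $H_0^d$. So there is a
vector $g$ of Laurent polynomials, nonzero modulo $\varpi$, with
$w_0(\Delta g)\geq w_0(g)+\eta$. Say that its first coordinate $g_1$
has the least valuation. Replace the first basis vector by $g$, and
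multiply the others by $g_1$. This shifts the valuations on $H_0^d$
and $H_x^d$ by a constant, so Step 1 remains valid. In blocks of sizes
$1$ and $d-1$, we now have
\[
A=\begin{pmatrix}A_{11}&A_{12}\\A_{21}&A_{22}\end{pmatrix},\qquad
w_0(A)\geq0,\quad w_0(A_{11}-1)\geq\eta,\quad w_0(A_{21})\geq\eta.
\]

Let $x$ be good. By Step 1, the first basis vector has valuation at
least $\eta-c$ in $H_x^d/H_xe_x$. So $H_xe_x$ is spanned by a vector
$(1,\la_x)$ with $w(\la_x)\geq\eta-c>c$. The quotient is isometric to
$H_x^{d-1}$, with $\Delta$ acting as $(A_{22}-\la_xA_{12})\ga-1$.
Hence
\[
L=A_{22}\ga-1
\]
also has loss at most $c$ on $H_x^{d-1}$. By both parts of Lemma
\ref{lem-transfer}, there is an interval $I=[\theta',\theta'']$ about
$\theta_0$ such that $L$ is bijective on $\calO_x(I)^{d-1}$, with loss
at most $c+1$, for all $x$ near the boundary. Shrinking $I$, we may
assume that $q\theta''\leq\theta_1$, and that throughout $I$ we have
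$w(A)\geq-1$ and $w(A_{11}-1),\,w(A_{21})\geq\eta-1$.

\emph{Step 3: for good $x$, the first coordinate of $e_x$ is a unit of
$\calO_x(I)$.} A vector $(1,\la)$ spans a $\ga$-stable line if
\[
\la=L^{-1}\big(-A_{21}+\la(A_{11}-1)+\la A_{12}\ga(\la)\big).
\]
Consider the ball of those $\la\in\calO_x(I)^{d-1}$ with
$w(\la,\theta)\geq c+3$ on $I$. By the estimates above, the right hand
side maps this ball to itself, and it raises the valuation of
differences by at least $1$. So there is a solution $\la$ in the ball.

The element $\ga$ multiplies $(1,\la)$ by $A_{11}+A_{12}\ga(\la)$,
which differs from $1$ by an element of valuation at least $c+2$. By
Step 1, the image of $(1,\la)$ in $H_x^d/H_xe_x$ must be zero. Thus
\[
e_x=F_x\cdot(1,\la),
\]
where $F_x\in\calO_x(I)$ is the first coordinate of $e_x$. Since $e_x$
vanishes nowhere, $F_x$ is a unit. Therefore
$w(e_x,\theta)=w(F_x,\theta)$ is affine on $I$. Let $\nu(x)\in\bbZ$ be
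its slope.

\emph{Step 4: the integer $\nu$ is constant.} Take rational numbers
$0<u_1<u_2$, with $u_2$ small. Lemma \ref{lem-section} gives a nonzero
morphism $\calR(\mu_a)\to D(V)$ over the annulus
$u_1\leq v(T)\leq u_2$. At a good $x$, its image lies in the first
step of the triangulation, by Step 1. The endomorphisms of a rank one
module are constants, so the morphism specializes to a constant
multiple of $e_x$. The constant is nonzero for all but finitely many
$x$.

Let $F=\sum b_{ij}T^iX^j$ be the first coordinate of this morphism.
The function
\[
\widetilde F(u,s)=\min\,(v(b_{ij})+iu+js)
\]
is continuous on the polygon $u_1\leq u\leq u_2$, $s\in uI$. Fix a
rational $u$. For all $x$ on the circle $v(T)=u$ outside finitely many
residue classes, $v(F(x),s)=\widetilde F(u,s)$ for every $s\in uI$.
Uncountably many of these $x$ are good, and for them
\[
\nu(x)=\frac{\widetilde F(u,u\theta'')-\widetilde F(u,u\theta')}
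{u(\theta''-\theta')}.
\]
The right hand side is continuous in $u$ and is an integer for
rational $u$. It is therefore constant. Its value is determined by the
circle $v(T)=u_2$, so it does not depend on $u_1$. Letting $u_1\to0$,
we find one integer $\nu$ such that $\nu(x)=\nu$ for good points $x$
arbitrarily near the boundary.

\emph{Step 5: conclusion.} Measure $e_x$ on $[\theta',q\theta'']$ by
means of a fixed embedding of $D$ as a summand of a free module. The
resulting function $w(e_x,\cdot)$ is concave, and on $I$ it differs
from the previous one by $O(1)$, uniformly in $x$. For the points of
Step 4, its chord over $I$ thus has slope $\nu+O(1)$. By concavity
this bounds its slopes on $[\theta'',q\theta'']$ from above. Equation
\ref{eqn-frob} now gives
\[
w(\alpha(x))=w(e_x,q\theta'')-w(e_x,\theta'')+O(1)\leq O(1).
\]
If $\varpi$ divided $a$, we would have
$w(\alpha(x))\geq w(\varpi)\to\infty$.
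\end{proof}

\subsection{Proof of the local theorem}\label{sect-proof}

\begin{proof}[Proof of Theorem \ref{thm-local}]
Choose a nonempty Zariski open $U\subset\{h\neq0\}$ over which $\scrC$
is finite \'etale, of degree $n$. Fix $i$. For $z\in U$ and $g\in G$,
put
\[
\calS(g)(z)=\sum_{x\mapsto z}\calT_x(g),\qquad
b(z)=\prod_{x\mapsto z}a_i(x),
\]
where $x$ runs over the geometric fiber. These are analytic functions
on $U$, bounded by $1$. By the Riemann extension theorem \cite{Ba}
they extend to $W$, and so they lie in $\Lambda$. Thus $b\neq0$, and
$\calS$ is a $\Lambda$-valued pseudocharacter. It is continuous,
because $\Lambda$ is compact and its specializations on $U$ are
continuous. We will show that $b\in\Lambda^\times$. By (T1), this
gives $|a_i|=1$ over $U$, and hence on all of $\scrC$ by density.

Call a character of $\calO_K^\times$ \emph{relevant} if it has the
form $\prod_j\kappa_j^{m_j}$, where the integers $m_j$ are not all
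zero and
\[
m_j\leq0\ \ (j\leq i),\qquad m_j\geq0\ \ (j>i),\qquad
\textstyle\sum_jm_j=0.
\]
On a regular line, such a character is a constant times a nonzero
power of $\omega$, because the $c_j$ are strictly monotone. The same
holds for the $\kappa_j/\kappa_{j'}$ with $j\neq j'$. So the weights
of all these characters form a countable set $\Omega$ of nonconstant
functions on $W$.

Consider any line that meets $U$ and on which no member of $\Omega$ is
constant. All but countably many of its points are generic and lie in
$U$. Lemma \ref{lem-pseudo}(2) gives a free $\calO[\![T]\!]$-module
$M$ with trace $r\calS$. For all but countably many points $z$ of the
line, $M_z\cong\bigoplus_{x\mapsto z}\rho_x^{\oplus r}$ after
extending scalars. By (T2), $M_z$ is then trianguline, with all the
characters $\delta_{1,x}$ first, then all the $\delta_{2,x}$, and so
on. Extend each $\kappa_j$ to a Galois character by
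$\kappa_j(\varpi_K)=1$, and put
\[
V=\Big(\bigwedge\nolimits^{rni}M\Big)\otimes(\kappa_1\cdots\kappa_i)^{-rn}.
\]
Then $V_z$ is trianguline. Its first character is $\mu_{b(z)^r}$, and
the others restrict on $\calO_K^\times$ to a fixed list of relevant
characters. By analytic continuation, each Sen polynomial of $V$ has
the root $0$, and its other roots are members of $\Omega$.

Suppose that $b$ vanishes at $z_0\in W(E)$. By the Baire category
theorem, there is $z_1\in U(E)$ at which every member of $\Omega$
takes a value different from its value at $z_0$. The line
$T\mapsto z_0+T(z_1-z_0)/\varpi$ is then of the kind just considered.
Proposition \ref{ppn-zero}, applied to $V$ and $a=b^r$ on the disk
$v(T)\geq1$, gives a contradiction. So $b$ has no zeros on $W$, and it
is therefore a unit times a power of $\varpi$.

Finally, take a regular line through a point of $U$. Proposition
\ref{ppn-boundary}, applied to the corresponding $V$ and $a=b^r$,
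shows that $\varpi\nmid b$. Hence $b$ is a unit.
\end{proof}

\subsection{Examples concerning the hypotheses}

\begin{exmp}[Small disks]
A small open disk in a Coleman family of positive slope has degree one
over itself, and is not ordinary. Its weight is nonconstant, but is
constant modulo $\varpi$. So in Proposition \ref{ppn-boundary} it is
not enough for the Sen weights to vary. The weight must reach the
boundary of weight space.
\end{exmp}

\begin{exmp}[The halo]
Over a boundary annulus of weight space, the eigencurves of \cite{LWX}
have finite pieces on which the slope is a positive multiple of
$v(T)$. So the bound $v(a(x))=O(v(T(x)))$ of Step 5 has the right
order, and the boundary alone cannot force a family to be ordinary.
\end{exmp}

\begin{exmp}[Induced families]
The induction to $G_{\bbQ_p}$ of the universal character of a
quadratic extension of $\bbQ_p$ is defined over an Iwasawa algebra,
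and is generically irreducible. So a family over a whole weight space
need not be ordinary if one drops (T2).
\end{exmp}

\section{Eigenvarieties}\label{sect-global}

\subsection{Review of eigenvarieties}\label{sect-axioms}

Let $F$ be a number field, $S$ a finite set of places containing those
above $p$, and $G=G_{F,S}$. Let $\Sigma$ be a set of places above $p$.
Let $\scrW$ be the space of continuous characters of a compact abelian
$p$-adic Lie group $H$ of positive dimension. Its connected components
are open polydisks. We consider a reduced rigid space $\scrE$, of pure
dimension $\dim\scrW$, with a weight map $\kappa\colon\scrE\to\scrW$
and the following properties.
\begin{itemize}
\item[(E1)] There is $U_p\in\calO(\scrE)^\times$, with $|U_p|\leq1$,
such that $(\kappa,U_p^{-1})$ is a finite map to a Fredholm
hypersurface in $\scrW\times\bbG_m$.
\item[(E2)] There are a continuous $d$-dimensional pseudocharacter
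$\calT\colon G\to\calO(\scrE)$ and, for $v\in\Sigma$, continuous
characters $\delta_{v,j}\colon F_v^\times\to\calO(\scrE)^\times$. On a
Zariski dense set of points, $\rho_x|_{G_{F_v}}$ is strictly
trianguline in the sense of \cite[\S6.3]{KPX}, with parameter
$(\delta_{v,j,x})_j$.
\item[(E3)] The functions
$a_{v,i}=(\delta_{v,1}\cdots\delta_{v,i})(\varpi_{F_v})$ satisfy
$|a_{v,i}|\leq1$, and $|U_p|$ is a constant times a monomial in the
$|a_{v,i}|$.
\item[(E4)] On $\calO_{F_v}^\times$, the character $\delta_{v,j}$ is a
fixed character times $\kappa\circ\iota_{v,j}$, for a continuous
homomorphism $\iota_{v,j}\colon\calO_{F_v}^\times\to H$. There is a
continuous homomorphism $\ell\colon H\to\bbZ_p$ with
$\ell\circ\iota_{v,j}=c_{v,j}\log N_{F_v/\bbQ_p}$, where for each $v$
the integers $c_{v,1},\dots,c_{v,d}$ are strictly monotone.
\end{itemize}
A point of $\scrE$ is \emph{ordinary} if $|a_{v,i}|=1$ there for all
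$v$ and $i$. A \emph{parallel line} is a map
$T\mapsto\kappa_0\cdot(1+T)^\ell$ from the open unit disk to $\scrW$,
where $\kappa_0\in\scrW$ is arbitrary.

\begin{exmp}[Hilbert modular forms]
Let $F$ be totally real, $d=2$, and $\Sigma$ the set of all places
above $p$. Take for $\scrE$ the reduced cuspidal eigenvariety of
\cite{AIP}, or the reduced eigenvariety \cite{Bu} of a totally
definite quaternion algebra split at $p$. The map $\ell$ moves all the
weights $k_\sigma$ by the same amount.
\end{exmp}

\begin{exmp}[Definite unitary groups]
Let $F$ be a CM field in which every place of $F^+$ above $p$ splits,
and let $\Sigma$ contain one place over each. Take for $\scrE$ the
reduced eigenvariety, with all weights varying, of a definite unitary
group in $d$ variables that is isomorphic to $\GL_d$ at these places
\cite{Ch1,Lo}. Here $H=\prod_{v\in\Sigma}(\calO_{F_v}^\times)^d$, and
we choose $\ell$ so that $c_{v,j}=j$.
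\end{exmp}

In both examples, (E1) and (E4) come from the construction. The
$a_{v,i}$ are, up to units, the normalized Hecke eigenvalues at $v$.
This gives (E3), and shows that ``ordinary'' means nearly ordinary in
Hida's sense. Property (E2) is the density of classical crystalline
points of sufficiently regular weight and small slope, together with
the interpolation of their Galois representations; see \cite{BeCh}.
None of this requires a hypothesis on the residual representation.

\subsection{Components of finite degree}

\begin{lem}\label{lem-T2}
For each $v\in\Sigma$, condition (T2) holds on $\scrE$ with $K=F_v$.
\end{lem}

\begin{proof}
Let $\scrC$ be an irreducible component. By \cite{Ch2}, $\calT$ takes
values in a complete Noetherian local domain $R\subset\calO(\scrC)$.
Take the module of Lemma \ref{lem-pseudo}(1), blow up to make it
locally free modulo torsion, and pull back to $\scrC$. On a suitable
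irreducible component we get a proper, surjective, generically finite
map $Y\to\scrC$, and a locally free family $M$ on $Y$ with trace
$\calT$. Its fibers are semisimple on a dense Zariski open set. By
(E2), they are strictly trianguline with parameter $(\delta_{v,j})_j$
on a Zariski dense set.

By \cite[Theorem 6.3.13]{KPX}, every fiber $M_y$ is then trianguline,
with a parameter that differs from $(\delta_{v,j,y})_j$ by algebraic
characters. By density, the Sen weights of $M_y$ are those of the
$\delta_{v,j,y}$. Above a generic weight these are distinct modulo
$\bbZ$ for each $\sigma$, so the algebraic characters are trivial.

The triangulation of $M_y$ induces one on each $G$-subquotient. Its
parameter is a subsequence of $(\delta_{v,j,y})_j$ up to algebraic
characters, and these are trivial for the same reason. The direct sum
of these triangulations, suitably ordered, is the one required on the
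semisimplification of $M_y$.
\end{proof}

\begin{thm}\label{thm-global}
Let $\scrE$ satisfy (E1)--(E4). Let $W$ be a connected component of
$\scrW$ or a parallel line. Let $\scrC$ be an irreducible component of
$\scrE\times_\scrW W$ of dimension $\dim W$, with its reduced
structure. The following are equivalent.
\begin{enumerate}
\item The fibers of $\scrC\to W$ are finite.
\item The morphism $\scrC\to W$ is finite.
\item Every point of $\scrC$ is ordinary.
\end{enumerate}
\end{thm}

\begin{proof}
By (E1), $\scrC$ is finite and surjective over an irreducible
component of a Fredholm hypersurface in $W\times\bbG_m$. By
\cite[Theorem 4.3.2]{Co}, this component is the zero locus of a
Fredholm series $P=1+\sum_{n\geq1}P_nY^n$. Since $|U_p|\leq1$, the
$P_n$ are bounded by $1$, and so they lie in $\Lambda$.

Assume (1). Some $z\in W$ is a zero of none of the nonzero $P_n$. The
entire function $P(z,Y)$ has finitely many zeros, so it is a
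polynomial. Hence $P$ is a polynomial. If $h$ is its leading
coefficient, then $\scrC\to W$ is finite and surjective over
$\{h\neq0\}$. By (E3) and Lemma \ref{lem-T2}, $\scrC$ is a trianguline
family of finite degree for each $K=F_v$. By (E4), every point of $W$
lies on a regular line. Theorem \ref{thm-local} gives (3).

Assume (3). By (E3), $|U_p|$ is constant on $\scrC$. So the zeros of
each $P(z,Y)$ lie on one circle, and are finite in number. As before,
$P$ is a polynomial. Its leading coefficient has constant absolute
value wherever it is nonzero, so it has no zeros. This gives (2).
Clearly (2) implies (1).
\end{proof}

\begin{cor}
Let $\scrC$ be an irreducible component of one of the Hilbert or
unitary eigenvarieties of \S\ref{sect-axioms}, lying over the
component $W$ of weight space. Suppose that $\scrC$ has a nonordinary
point. Then $\scrC$ has points of arbitrarily large slope above every
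weight in $W$ outside a countable union of hypersurfaces.
\end{cor}

\begin{proof}
By the theorem, $P$ is not a polynomial. Away from the zeros of its
nonzero coefficients, $P(z,Y)$ is entire and not a polynomial, so its
zeros are unbounded.
\end{proof}

\begin{rem}
The argument uses Galois representations in an essential way. It says
nothing about eigenvarieties for which (E2) is unknown. It also does
not decide whether a nonordinary component has infinite fibers above
\emph{every} weight.
\end{rem}

\end{document}
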